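\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\be{\begin{equation}} \def\ee{\end{equation}}
\def\la{\lambda} \def\ph{\varphi} \def\ep{\varepsilon} \def\dl{\delta}
\def\t{\tau} \def\s{\sigma} \def\z{\zeta} \def\iy{\infty} \def\pl{\partial}
\def\Pr{\mathbb P} \def\E{\mathbb E} \def\Z{\mathbb Z} \def\R{\mathbb R}
\def\cP{{\cal P}} \def\cL{{\cal L}} \def\cS{{\cal S}} \def\cN{{\cal N}}
\newcommand{\sect}[2]{\setcounter{equation}{0}%
\renewcommand{\theequation}{#1.\arabic{equation}}%
\begin{center}{\bf #2}\end{center}}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\begin{document}

\hfill Claude. Autonomous unpublished manuscript

\begin{center}{\bf The Pearcey Sheet}\end{center}

\begin{abstract}
Multi-path last passage times across Brownian motions depend on an initial
time and a final time. At the edge of the spectrum their joint limit is the
{\it Airy sheet}. This paper constructs the corresponding limit at a cusp,
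where the number of paths is proportional to the number of lines. We call it
the {\it Pearcey sheet}. More generally we show, for arbitrary drifts, that
whenever nonintersecting Brownian motions have a local limit the two-parameter
field has one also, given by an explicit maximum over filled Young diagrams.
This includes the bulk. The Pearcey sheet solves a deterministic equation: it
is the motion of infinitely many vibrating strings which collide elastically.
The Pearcey process with white noise velocities is an invariant measure for
this equation, the equilibrium solution is pathwise unique, and the set where
two strings collide has Hausdorff dimension $1/2$.
\end{abstract}

\sect{1}{I. Introduction}

Nonintersecting Brownian motions have three generic local limits: the sine
process in the bulk, the Airy process at an edge, and the Pearcey process at a
cusp \cite{BH,TW}. For the second of these we now know that one time parameter
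is only part of the picture. The paths arise from last passage percolation, a
passage time has a beginning as well as an end, and letting both vary leads to
the Airy sheet of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. The finite model
has this second parameter at every point of its spectrum. What becomes of it
in the bulk and at a cusp?

To describe the model, let $f_1,\ldots,f_N$ be continuous functions on $\R$. A
{\it path} from time $s$ to time $t$ is given by
$s=r_N\le\cdots\le r_0=t$. It occupies line $i$ during $(r_i,r_{i-1})$ and has
weight $\sum(f_i(r_{i-1})-f_i(r_i))$. Let $L_k(s,t)$ be the largest total
weight of $k$ paths which occupy strictly ordered lines at almost all times,
and set
\[\la_k(s,t)=L_k(s,t)-L_{k-1}(s,t),\qquad L_0=0.\]
Then $\la_1\ge\cdots\ge\la_N$. If the $f_i$ are independent standard Brownian
motions with drifts $a_i$, then $\la(s,\cdot)$ is a family of nonintersecting
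Brownian motions with these drifts. With half the drifts positive and half
negative this is, after a change of time, the model of Tracy and Widom
\cite{TW}, and the cusp is found at $k=N/2$.

The edge concerns boundedly many paths. There the Airy sheet was obtained in
\cite{DOV} from semi-infinite geodesics in the Airy line ensemble, and its
multi-path version by Dauvergne and Zhang \cite{DZ}. The work closest to ours
is that of Dauvergne and Syed \cite{DS}, who recently gave another
construction, by a ``down-the-middle'' identity involving finitely many Airy
lines. In all of these the paths end on a top line. In the bulk or at a cusp
the limit has no top line and no function $L_k$, since infinitely many paths
are present, and we know of no earlier two-parameter limit. We shall subtract
the contribution of the infinitely many paths and show that what is left is
finite and local.

Write $z=(s,t)$, and $z'\le z$ if $s'\le s$ and $t'\le t$. A {\it nested path}
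is a curve $x\mapsto(s(x),t(x))$ with $t-s=x$, $s$ nonincreasing and $t$
nondecreasing. Horizontal and vertical lines are examples. Consider functions
$\la_j$, indexed by an interval $J$ of integers, on a rectangle
$R=[s_0,s_1]\times[t_0,t_1]$. From their values on the two lower sides
$s=s_0$ and $t=t_0$ we form
\be\ph_j(s,t)=\la_j(s,t_0)+\la_j(s_0,t)-\la_j(s_0,t_0),\qquad
w_j=\ph_j-\ph_{j+1}.\label{free}\ee
A {\it filling for $k$ below $z$} is a finite Young diagram $D$ together with
points $z_{pq}\in R$, $z_{pq}\le z$, one for each box $(p,q)$, which decrease
weakly along rows and down columns. Its {\it value} is
\[-\sum_{(p,q)\in D}w_{k+q-p}(z_{pq}).\]
We allow only diagrams for which all the terms are defined. The empty diagram
has value 0. Let $U_k(z)$ be the supremum of the values. The basic formula is
\be\la_k=\ph_k+U_k-U_{k-1}.\label{main}\ee

Now take a sequence of Brownian models, the $n$th having any number $N_n$ of
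lines and any drifts. Choose an index $k_n$, a constant $c_n$ and a time
$T_n\to\iy$, and set
\[\la^n_j(s,t)=\la_{k_n+j}(s,T_n+t)-c_n.\]
(Brownian scaling can be absorbed into the drifts and $T_n$. The index and the
drifts may be random, provided they are independent of the noise.) We assume
that $\{j:1\le k_n+j\le N_n\}$ eventually agrees with an interval $J$ on each
finite set. Convergence will mean convergence in distribution, for uniform
convergence of finitely many of the functions on compact sets.

\stmt{Theorem 1}{Suppose $\la^n(0,\cdot)$ converges to a process
$\cL=(\cL_j)_{j\in J}$ whose points are almost surely distinct at each fixed
time. Then $\la^n$ converges to a continuous field $\cS$ on $\R^2$. Along each
nested path $\cS$ has the law of $\cL$. On each rectangle, almost surely, the
suprema $U_k$ are attained and $\cS$ satisfies (\ref{main}). The law of $\cS$
is invariant under $(s,t)\to(s+c,t+c)$ and $(s,t)\to(-t,-s)$.}

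Nothing else is assumed about $\cL$, such as a kernel or a rate of growth.
Since the lower sides of a rectangle form a nested path, (\ref{main}) gives
the sheet there as an explicit function of one copy of $\cL$. Our main example
is the following.

\stmt{Theorem 2}{Let $N=2n$, with $n$ drifts equal to $N^{1/4}$ and $n$ equal
to $-N^{1/4}$. Then $\la_{n+j}(s,N^{1/2}+t)$, $j\in\Z$, converges to a field
which satisfies the conclusions of Theorem 1. Here $\cL$ is the Pearcey
process $\cP$, a family of continuous nonintersecting paths whose
correlations are given by the extended Pearcey kernel.}

This field is the {\it Pearcey sheet}.\footnote{The existence of $\cP$ as a
process of labelled paths was anticipated in \cite{TW} and is discussed in
\cite{Ha,HYZ}. We need it as an input, and include a proof.} In the same way
we obtain a {\it sine sheet} in the bulk. At the edge the hypothesis of
Theorem 1 is the theorem of Corwin and Hammond \cite{CH}, and one recovers the
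Airy sheet.

The sheets obey a local law. Think of $x=t-s$ as position and $u=s+t$ as time,
so that $\pl_s\pl_t=\pl_u^2-\pl_x^2$. Then $\ph_j$ is the free motion of a
vibrating string. We call an ordered family of continuous functions $\la_j$ an
{\it elastic sheet} if no three of them agree at any point and, for every
rectangle $R$ and every $k$:

\medskip
\noindent(E1) If $\la_{k-1}>\la_k>\la_{k+1}$ on $R$, then $\la_k=\ph_k$ on $R$.

\noindent(E2) If $\la_{k-1}>\la_k$ and $\la_{k+1}>\la_{k+2}$ on $R$, then on
$R$
\[\la_k=\ph_k+v,\quad \la_{k+1}=\ph_{k+1}-v,\qquad
v(z)=\max\{0,\,-w_k(z'):\ z'\in R,\ z'\le z\}.\]

\noindent In (E2) the sum of the two strings moves freely, and their
difference is $w_k+2v$. This is the formula of Bamberger and Schatzman
\cite{BS} for a string which rebounds from a flat obstacle without loss of
energy. An elastic sheet satisfies
\be(\pl_u^2-\pl_x^2)\,\la_k=\nu_k-\nu_{k-1},\label{wave}\ee
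where $\nu_k$ is a positive measure carried by $\{\la_k=\la_{k+1}\}$. (Near
that set $\nu_k$ is $\pl_s\pl_t\la_k$, which is positive by (E2).)

We say that a random elastic sheet indexed by $\Z$ is {\it in equilibrium} if
along every nested path it has the law of $\cP$.

\stmt{Theorem 3}{{\rm(a)} The Pearcey sheet is elastic, and is the only law of
an elastic sheet in equilibrium.

{\rm(b)} At each fixed time $u$ the strings form a Pearcey process in $x$, and
their velocities $\pl_u\la_j$ are independent white noises, independent of the
positions.

{\rm(c)} Two elastic sheets in equilibrium, on one probability space, which
have the same positions and velocities at some fixed time agree almost surely
at all later times. The Pearcey sheet is a measurable function of its
positions and velocities at any one time.

{\rm(d)} Almost surely each collision set $\{\la_k=\la_{k+1}\}$ has Hausdorff
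dimension $1/2$.}

Thus the Pearcey process is a state of thermal equilibrium for an infinite
deterministic mechanical system, and the last passage model selects the motion
of that system. The dimension in (d) is the one found in \cite{BGH} for
exceptional endpoints in the Airy sheet.

In Section II we derive (\ref{main}) for finitely many lines. It is a form of
the identity of \cite{DS}, which has an antecedent in \cite{NY}, arranged so
that it no longer refers to the top line. The derivation is the classical
solution of the two-dimensional Toda equations \cite{LS}, whose connection
with multi-path polymers was observed in \cite{OW}. The real task is to bound
the size of the best diagram uniformly in $N$, $k$ and the drifts. This is done
in Sections III and IV. Like \cite{DS}, we use Wu's idea \cite{Wu} of
comparing with free Brownian motions by log-concavity. In place of asymptotics
for the positions of distant paths we use a monotonicity of the mean gaps,
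and an argument showing that crowding at any scale forces a small gap at an
earlier time. Theorems 2 and 3 are proved in Sections V and VI.

Some questions remain. Our uniqueness statement is for solutions in
equilibrium, not for arbitrary solutions. We do not know whether the motion is
ergodic, and we have no closed formula for the joint distribution of the sheet
at two points which do not lie on a nested path.

\sect{2}{II. The variational formula}

In this section $J=\{1,\ldots,N\}$, the $f_i$ are arbitrary continuous
functions, and $s_1<t_0$. Put $z_0=(s_0,t_0)$. We shall show that on $R$
\be L_k(s,t)+L_k(z_0)-L_k(s,t_0)-L_k(s_0,t)=U_k(s,t).\label{LU}\ee
Taking differences in $k$ gives (\ref{main}). Both sides are continuous in $f$
for the uniform norm and continuous in $(s,t)$, so we may assume that $f$ is
smooth and that $s>s_0$, $t>t_0$.

Let $\beta>0$, let $E$ be the matrix with ones just below the diagonal, and
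define $M(s,t)$ by
\[\pl_tM=M\,(\beta\,{\rm diag}(f_i'(t))+E),\qquad M(s,s)=I.\]
Then also $\pl_sM=-(\beta\,{\rm diag}(f_i'(s))+E)\,M$. The entry $M_{ij}$ is
the integral of $e^{\beta\cdot{\rm weight}}$ over the jump times of a path from
line $i$ to line $j$. Set $G_{ij}=(-1)^{i-1}M_{N+1-i,j}$, and let $\t_k$ be the
leading $k\times k$ minor of $G$. It equals the minor of $M$ with the last $k$
rows and first $k$ columns. By the Karlin--McGregor formula it is the integral
of $e^{\beta\cdot{\rm weight}}$ over disjoint $k$-tuples of paths. So $\t_k>0$,
and by Laplace's method $\beta^{-1}\log\t_k\to L_k$ uniformly on $R$ as
$\beta\to\iy$.

We have
\[\pl_sG=({\rm diagonal}+E^T)\,G,\qquad \pl_tG=G\,({\rm diagonal}+E),\]
where the first diagonal matrix depends only on $s$ and the second only on
$t$. Hence
\be G(s,t)=G(s,t_0)\,G(z_0)^{-1}\,G(s_0,t).\label{Gfac}\ee
Write $G=G_-hG_+$ with $G_-$ and $G_+$ lower and upper unitriangular and $h$
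diagonal, so that $h_j=\t_j/\t_{j-1}$. If $b=hG_+$, the matrix
\[(\pl_sb)\,b^{-1}=G_-^{-1}({\rm diagonal}+E^T)\,G_--G_-^{-1}\pl_sG_-\]
is upper triangular by its left side, and its part above the diagonal is $E^T$
by its right side. It follows that $G_+(s,t_0)=X(s)\,G_+(z_0)$, where
\[X'=\Big(\sum_j\frac{h_{j+1}}{h_j}(s,t_0)\,e_{j,j+1}\Big)X,\qquad X(s_0)=I,\]
and $e_{ij}$ are the matrix units. Similarly
$G_-(s_0,t)=G_-(z_0)\,\tilde X(t)$, where
\[\tilde X'=\tilde X\Big(\sum_j\frac{h_{j+1}}{h_j}(s_0,t)\,e_{j+1,j}\Big),
\qquad\tilde X(t_0)=I.\]
Substituting into (\ref{Gfac}) and using the Cauchy--Binet formula we obtain,
with $[k]=\{1,\ldots,k\}$,
\be\t_k(s,t)=\t_k(s,t_0)\,\t_k(s_0,t)\sum_{|I|=k}
\det X_{[k],I}\ \det\tilde X_{I,[k]}\ \prod_{i\in I}h_i(z_0)^{-1}.\label{CB}\ee

The sets $I$ correspond to the diagrams $D$ with at most $k$ rows and $N-k$
columns: $I$ is reached from $[k]$ by moves $j\to j+1$, one with $j=k+q-p$ for
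each box $(p,q)$. Differentiating a minor of $X$ makes one such move in its row
set. Iterating, we find that $\det X_{[k],I}$ is the integral of
$\prod(h_{j+1}/h_j)(s_{pq},t_0)$ over $s_{pq}\in[s_0,s]$ decreasing along rows
and columns. There is a similar formula for $\tilde X$. Also
$\prod_Ih_i^{-1}=\t_k^{-1}\prod_D(h_j/h_{j+1})$. So (\ref{CB}) becomes
\[\frac{\t_k(s,t)\,\t_k(z_0)}{\t_k(s,t_0)\,\t_k(s_0,t)}=
\sum_D\int\prod_{(p,q)\in D}\frac{h_{j+1}}{h_j}(s_{pq},t_0)\,
\frac{h_{j+1}}{h_j}(s_0,t_{pq})\,\frac{h_j}{h_{j+1}}(z_0)\ ds_{pq}\,dt_{pq}.\]
The factor belonging to a box is $\exp\{-\beta(w_j(s_{pq},t_{pq})+o(1))\}$, so
Laplace's method gives (\ref{LU}).

Next we deduce (E1) and (E2). Write $g_k=\la_k-\la_{k+1}$, so that
\[g_k=w_k+2U_k-U_{k-1}-U_{k+1}.\]
Suppose $U_k(z)>0$, and let $z'=z_{11}$ in a best filling. Then
$U_k(z)=U_k(z')$. Deleting the first column leaves a filling for $k+1$ below
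$z'$, and the first column without its top box is a filling for $k-1$ below
$z'$. Therefore
\be U_k(z)\le-w_k(z')+U_{k-1}(z')+U_{k+1}(z')=2U_k(z)-g_k(z').\label{corner}\ee
So $U_k$ takes no values strictly between 0 and $\min_Rg_k$. It is continuous
and vanishes at $z_0$, so if $g_k>0$ on $R$ then $U_k=0$ on $R$. This gives
(E1). Under the hypothesis of (E2) we have $U_{k-1}=U_{k+1}=0$, and the
inequality in (\ref{corner}) shows that a single box is best. This gives (E2).

The hypotheses of (E1) and (E2) are open conditions and their conclusions are
closed. So both properties are inherited by locally uniform limits, in
particular by all the fields $\cS$ of Theorem 1.

\sect{3}{III. Estimates for nonintersecting Brownian motions}

Let $A={\rm diag}(a_i)$, let $H(x)$ be Hermitian Brownian motion with
$\E|H_{ij}(x)|^2=x$, and let $Y_1(x)>\cdots>Y_N(x)$ be the eigenvalues of
$xA+H(x)$. This is a Markov process. In this section and the next we write
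$g_j(x)=Y_j(x)-Y_{j+1}(x)$. We use two known facts about the Brownian last
passage model.

First, $x\mapsto\la(s,s+x)$ has the law of $Y$
\cite{OY,BJ,BBO}.\footnote{The drifts may be in any order. By the
Cameron--Martin formula they multiply the driftless law, in both models, by
the same Harish-Chandra--Itzykson--Zuber function of the final position.}
Second, the values $\la(s,t)$ with $s_0\le s\le t\le t_0$ are functions of
$\la(s_0,\cdot)$ on $[s_0,t_0]$. This is the isometry property of the RSK
correspondence \cite{NY,BBO}, \cite[Prop.~4.1]{DOV}.

\stmt{Lemma 1}{Along any nested path $\la$ has the law of $Y$.}

This is an instance of shift invariance \cite{Da,DS}. By continuity it suffices
to consider a staircase starting from $s=t$. Suppose a step starts at
$(s_0,t_0)$ and increases $t$. By the second fact the earlier values are
functions of $\la(s_0,\cdot)$ on $[s_0,t_0]$, and by the first fact the
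continuation, given these, is that of the Markov process $Y$. Replacing
$f_i(r)$ by $-f_{N+1-i}(-r)$ replaces $\la(s,t)$ by $\la(-t,-s)$ and only
permutes the drifts. So the same holds for a step which decreases $s$.

\stmt{Lemma 2}{The finite-dimensional distributions of $Y$ are log-concave. If
$\Phi\ge0$ is a convex function of finitely many values of a path, and $B$ is
standard Brownian motion in $\R^N$, then $\E\,\Phi(Y-\E Y)\le\E\,\Phi(B)$.}

The argument is that of \cite{Wu}. Take Brownian motions with strictly ordered
drifts and starting points, conditioned never to meet. The conditioning event
is convex and has positive probability. By Pr\'ekopa's theorem the
finite-dimensional laws have log-concave densities with respect to those of
the free motions. Harg\'e's theorem \cite{Hg} says that if a probability
measure has a log-concave density with respect to a Gaussian one then, after
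both are centered, it gives the smaller integral to every convex function. So
the lemma holds for the conditioned motions. They form the Doob transform by
$\det(e^{a_iy_j})$ of the motion killed at collisions \cite{BBO}, and converge
to $Y$ as the starting points tend to 0 and the drifts to the given ones. The
variances stay bounded, so the means converge, and Fatou's lemma finishes the
proof.

\stmt{Lemma 3}{The mean gap $\E\,g_j(x)$ is nondecreasing in $x$.}

For fixed $x$ we may use the matrix $xA+\sqrt x\,H(1)$. If $e_j$ are its unit
eigenvectors and $q_j=\langle e_j,Ae_j\rangle$, the derivative in $x$ of its
$j$th eigenvalue is $Y_j/2x+q_j/2$. Given the eigenvalues, the eigenvectors
have density proportional to $\exp\sum Y_jq_j$ with respect to Haar measure.
Interchanging $e_j$ and $e_{j+1}$ shows that $\E(q_j-q_{j+1}\,|\,Y)\ge0$. So
$\E\,g_j$ has a nonnegative derivative.

The next lemma is what frees us from assumptions on the limit.

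\stmt{Lemma 4}{Let $K\ge1$ and $r=25K^2$. For each $\dl>0$ there is $m_0$,
depending only on $K$ and $\dl$, such that for $x\ge2r$
\[\Pr\big(Y_k(x)-Y_{k+m}(x)\le K\sqrt m\ \mbox{ for some }m\ge m_0\big)
\le2\,\Pr\big(g_k(x-r)<\dl\big).\]
The same holds with $Y_{k-m}-Y_k$ on the left and $g_{k-1}$ on the right.}

Given the matrix at time $x$, its past is a Brownian bridge from 0. So, given
$Y(x)$, the vector $Y(x-r)$ has the law of $(1-r/x)\,y(r')$, where
$r'=r/(1-r/x)\in[r,2r]$ and $y$ is Dyson's Brownian motion
\[dy_j=dB_j+\sum_{l\ne j}\frac{dt}{y_j-y_l}\]
started from $Y(x)$. Suppose the event on the left occurs, and take the least
$m$. It is enough to show that $y_k(r')-y_{k+1}(r')<\dl$ with probability at
least $1/2$.

Let $\tilde y$ be Dyson's motion of the particles $k,\ldots,k+m$ alone, with the
same starting points and the same $B_j$. The drift of $y_j-y_{j+1}$ is
\[\frac2{y_j-y_{j+1}}-\sum_{l\ne j,j+1}
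\frac{y_j-y_{j+1}}{(y_j-y_l)(y_{j+1}-y_l)}.\]
It increases with each of the other gaps, and also when particles are removed.
So the differences $d_j=(y_j-y_{j+1})-(\tilde y_j-\tilde y_{j+1})$, for
$k\le j<k+m$, are continuously differentiable, start at 0, and satisfy
$d_j'\le\sum_ic_{ji}d_i$ with locally bounded coefficients, $c_{ji}\ge0$ for
$i\ne j$. Hence $d_j\le0$.

Up to a translation, $\tilde y(r')/\sqrt{r'(m+1)}$ is the spectrum of $W+A'$,
where $W$ is a GUE matrix of size $m+1$ with entries of variance $1/(m+1)$ and
$A'$ is diagonal with $\|A'\|\le1/10$. By rigidity its two largest eigenvalues
differ by $O(m^{-3/5})$ with probability tending to 1, uniformly in
$A'$.\footnote{We use \cite[Cor.~2.6]{EKS}: if $A'$ and the solution of the
Dyson equation are bounded, each eigenvalue is within $m^\ep$ local spacings
of its quantile, except with probability $O(m^{-1})$. Here the solution has
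entries $1/(a_i'-\omega)$ whose mean square modulus is at most 1, so they are
bounded by $5/4$. By Biane's description \cite{Bi} the density is supported on
one interval, since $\{p:\ {\rm avg}_i\,(p-a_i')^{-2}>1\}$ is an interval. The
ends of that interval are at distance at least $4/5$ from the $a_i'$, so the
density vanishes like a square root, uniformly in $A'$. The spacing at the
edge is therefore $O(m^{-2/3})$.} Thus
$\tilde y_k(r')-\tilde y_{k+1}(r')=O(Km^{-1/10})$ with probability tending to
1, which gives the first assertion. The second follows on replacing $Y$ by
$-Y$.

\sect{4}{IV. The scaling limit}

We first bound the diagrams. Fix a rectangle with $s_1<t_0$, and put
\[x_1=t_0-s_1,\qquad x_0=t_0-s_0,\qquad x_2=t_1-s_0,\qquad\ell=x_2-x_1.\]
By Lemma 1 we may identify the values of $\la$ on its lower sides with $Y$ on
$[x_1,x_2]$. Let the {\it size} of a filling be the length of the longer of its
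first row and first column.

\stmt{Lemma 5}{There is $r$ depending only on $\ell$, and for $\ep,\dl>0$ there
is $M$ depending only on $\ell,\ep,\dl$, with the following property. If
$x_1\ge2r$, the probability that some filling for $k$ of size greater than $M$
has positive value is at most
\[\ep+2\,\Pr\big(g_k(x_1-r)<\dl\big)+2\,\Pr\big(g_{k-1}(x_1-r)<\dl\big).\]
Terms which refer to nonexistent gaps are omitted.}

Let $\xi_j(x)$ be $Y_j(x)-Y_j(x_1)$ minus its mean, and
$\gamma_j=\xi_j-\xi_{j+1}$. For $(s,t)\in R$ put $x'=t_0-s$ and $x''=t-s_0$, so
that $x_1\le x'\le x_0\le x''$. Then $w_j=g_j(x')+g_j(x'')-g_j(x_0)$, and
Lemma 3 gives
\be w_j(s,t)\ge g_j(x_1)+\gamma_j(x')+\gamma_j(x'')-\gamma_j(x_0).\label{wlow}\ee

Decompose a diagram into the hooks based at its diagonal boxes. The arm of a
hook, with the diagonal box included, carries the indices $k,\ldots,k+p-1$. The
leg carries $k-1,\ldots,k-q$. Different hooks have different $p$ and different
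$q$. Along an arm both $x'$ and $x''$ are monotone. So by (\ref{wlow}) the arm
contributes at most
\[\alpha_p=-\big(Y_k(x_1)-Y_{k+p}(x_1)\big)+3Z_p,\qquad
Z_p=\sup\Big|\sum_{j=k}^{k+p-1}\gamma_j(y_j)\Big|,\]
where the supremum is over monotone sequences $y_j\in[x_1,x_2]$. A leg
contributes at most the analogous quantity $\alpha_q'$, with $\alpha_0'=0$.

The sum in $Z_p$ equals
\[\xi_k(y_k)+\sum_{j=k+1}^{k+p-1}\big(\xi_j(y_j)-\xi_j(y_{j-1})\big)
-\xi_{k+p}(y_{k+p-1}).\]
Suppose for the moment that the $\xi_j$ were independent Brownian motions. Then
$Z_p$ would be a supremum of Gaussian variables of variance at most $3\ell$.
Its mean would be at most $C\sqrt{\ell p}$, since up to end effects the middle
sum is the weight of a path across at most $p$ lines, and the largest such
weight is distributed as the top eigenvalue of a GUE matrix. Gaussian
concentration would give
$\E\,e^{\theta Z_p}\le\exp(C\theta\sqrt{\ell p}+3\theta^2\ell/2)$. Now
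$e^{\theta Z_p}$ is a convex function of the $\xi_j$, so by Lemma 2 and monotone
convergence the same bound holds for the true $\xi_j$. Taking
$\theta=\sqrt{p/\ell}$ we obtain, with an absolute constant $C_1$,
\be\Pr\big(Z_p>C_1\sqrt{\ell p}\big)\le e^{-p},\qquad
\E Z_p\le C_1\sqrt{\ell p}.\label{Zp}\ee

Apply Lemma 4 at $x_1$ with $K=3C_1\sqrt\ell+1$, and increase $m_0$ so that
$\sum_{p\ge m_0}e^{-p}<\ep/4$. By (\ref{Zp}) and Markov's inequality there is
$C_2=C_2(\ell,\ep,\dl)$ such that, outside an event whose probability is
bounded as in the statement,
\[\alpha_p\le-\sqrt p\ \mbox{ and }\ \alpha'_p\le-\sqrt p\quad(p\ge m_0),
\qquad\sum_{p<m_0}\big(\alpha_p^++(\alpha_p')^+\big)\le C_2.\]
Since no arm length or leg length is repeated, a filling with an arm or leg of
length $p\ge m_0$ then has value at most $C_2-\sqrt p$. This proves the lemma.

We can now prove Theorem 1. Fix a rectangle $R$ in the coordinates of $\la^n$.
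By Lemma 1 the values of $\la^n$ on its lower sides have the law of
$\la^n(0,\cdot)$ on a fixed interval, so they converge to $\cL$ on that
interval. Let $U_k^M$ be defined as $U_k$ is, but with fillings of size at most
$M$. As an element of $C(R)$ it is a continuous function of the boundary values
of finitely many lines.

Lemma 5 applies for large $n$ because $T_n\to\iy$. (If the parameters are
random we apply it conditionally and average.) The two gaps in it are taken at
a fixed time of $\la^n(0,\cdot)$, where the points of $\cL$ are distinct. So by
taking $\ep$ and $\dl$ small we see that
\be\lim_{M\to\iy}\limsup_{n\to\iy}\ \Pr\big(\mbox{a filling for $k$ of size
$>M$ has positive value}\big)=0.\label{stab}\ee
The existence of a filling of positive value with size in $(M,M']$ is an open
condition on the boundary values. Letting $n\to\iy$ and then $M'\to\iy$, we find
that the probability in (\ref{stab}), computed for $\cL$, also tends to 0 as
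$M\to\iy$. So for boundary values $\cL$ we have almost surely $U_k=U_k^M$ on
$R$ for large $M$, and the suprema are attained.

For each $M$ the functions $\ph_k+U_k^M-U_{k-1}^M$ built from $\la^n$ converge,
jointly in $k$, to those built from $\cL$. By (\ref{main}) and (\ref{stab})
they coincide with $\la^n_k$ with probability near 1 when $M$ is large. Hence
$\la^n$ converges on $R$ to the field given by (\ref{main}) with boundary
values $\cL$. Since $R$ was arbitrary, $\la^n$ converges on $\R^2$. The
statement about nested paths follows from Lemma 1. The two symmetries hold for
each $n$, by stationarity of the increments of $f$ and by the reversal used in
the proof of Lemma 1. This completes the proof of Theorem 1.

Adding one constant to all the boundary values does not change the $U_k$. So
the theorem and its proof hold also if all the families are regarded modulo a
common additive constant. This is the form needed in the bulk.

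\sect{5}{V. The cusp and the bulk}

To prove Theorem 2 we must show that $Y^n_j(\t)=Y_{n+j}(T+\t)$ converges, where
$T=\sqrt{2n}$ and the drifts are $\pm\sqrt T$. Set
\[F_\t(\s)=e^{(T+\t)\s^2/2}\,(1-\s^2/T)^{T^2/2}.\]
After the change of time which turns a Brownian bridge into a Brownian motion
with drift, the result of \cite[\S II]{TW} is that $Y^n$ is determinantal with
extended kernel
\be-\frac1{4\pi^2}\int_C\int_{-i\iy}^{i\iy}\frac{F_{\t'}(\s)}{F_\t(\z)}\,
e^{y\z-y'\s}\,\frac{d\s\,d\z}{\s-\z}\ -\
{\bf1}_{\t<\t'}\,\frac{e^{-(y-y')^2/2(\t'-\t)}}{\sqrt{2\pi(\t'-\t)}}.
\label{kernel}\ee
We take $C$ to have two components, which wind positively about $\pm\sqrt T$.
The right one consists of the rays $\arg\z=\pm\pi/6$, $|\z|\ge1$, joined by the
short arc of the unit circle, and the left one is its negative.

We have
\[\log F_\t(\s)=\frac{\t\s^2}2-\frac12\int_0^{\s^2}\frac{\rho\,d\rho}{1-\rho/T}
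\ \longrightarrow\ \frac{\t\s^2}2-\frac{\s^4}4.\]
Put $\Psi_T(p)=\int_0^p\rho\,(1+\rho/T)^{-1}d\rho$. On the imaginary axis and on
the rays of $C$, respectively,
\[\log|F_\t(\s)|=-\tfrac12\t|\s|^2-\tfrac12\Psi_T(|\s|^2),\qquad
\log|F_\t(\z)|\ge\tfrac14\t|\z|^2+\tfrac14\Psi_T(|\z|^2).\]
(For the inequality, note that
$\Re\,[e^{2\pi i/3}/(1-pe^{\pi i/3})]\le-1/(2+2p)$ for $p\ge0$.) Since $\Psi_T$
increases with $T$ and $\Psi_T(p)\sim Tp$, these give Gaussian bounds, uniform
for large $n$ and bounded $\t$. So (\ref{kernel}) converges, as in \cite{TW},
to the same expression with $F_\t(\s)=e^{\t\s^2/2-\s^4/4}$. This is the
extended Pearcey kernel. The unlabelled configurations at finitely many times
therefore converge.

To control the labels let $\cN_\t(y)$ be the number of points above $y$ at time
$\t$, minus $n$. We claim that
\be\E\,\theta^{\,\cN_\t(y)}=\det(I+Q),\qquad
Q(\z,\z')=c(\z)\,\frac{e^{y\z}}{F_\t(\z)}\ \frac1{2\pi i}\int_{-i\iy}^{i\iy}
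\frac{F_\t(\s)\,e^{-y\s}\,d\s}{(\s-\z)(\s-\z')}.\label{count}\ee
Here the determinant is the Fredholm series on $C$ with measure $d\z/2\pi i$,
and $c$ equals $\theta-1$ on the left component and $1-\theta^{-1}$ on the
right. (Kernels of this type were used in \cite{BC}.)

By continuity it is enough to prove this for distinct drifts $a_j$ near
$\pm\sqrt T$, with $F(\s)=e^{(T+\t)\s^2/2}\prod(\s-a_j)$. The ensemble is then
biorthogonal, with the dual bases
\[\phi_j(y)=\frac{e^{a_jy}}{F'(a_j)},\qquad
\psi_i(y)=\frac1{2\pi i}\int_{-i\iy}^{i\iy}\frac{F(\s)\,e^{-y\s}}{\s-a_i}\,d\s,\]
and so $\E\,\theta^{\,\cN+n}=\det(\dl_{ij}+(\theta-1)\int_y^\iy\psi_i\phi_j)$.
Let
\[Q_{ij}=\frac{e^{a_jy}}{F'(a_j)}\ \frac1{2\pi i}\int_{-i\iy}^{i\iy}
\frac{F(\s)\,e^{-y\s}\,d\s}{(\s-a_i)(\s-a_j)}.\]
If $a_j<0$ then $\int_y^\iy\psi_i\phi_j=Q_{ij}$. If $a_j>0$ we integrate over
$(-\iy,y)$ instead, and find $\dl_{ij}+Q_{ij}$. Dividing these $n$ columns by
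$\theta$ gives $\det(\dl_{ij}+c(a_j)Q_{ij})$, which is (\ref{count}) evaluated
by residues.

By our bounds and Hadamard's inequality (\ref{count}) converges, uniformly for
bounded $\t,y$ and $|\theta|=1$. So $\cN_{\t_n}(y)$ has a limit law on $\Z$
whenever $\t_n\to\t$, and the law depends only on $\t$ and $y$. Since
$\Re\,\z^2>0$ on $C$, the limiting determinant with $y=0$ tends to 1 as
$\t\to+\iy$. Thus, in the limit,
\be\Pr(\cN_\t(0)=0)\to1\quad\mbox{as }\t\to+\iy.\label{pin}\ee

The event $Y_j^n>y$ is the event $\cN(y)\ge j$, so $Y_j^n(\t_n)$ converges in law
on $[-\iy,\iy]$. Its law is log-concave, so either it is tight or its mass on
each compact set tends to 0. The $j$ for which it is tight form an interval,
symmetric under $j\to1-j$. If this interval were finite the limiting point
process would have a bounded number of points, because the labels of the
points in any compact set are tight. But the expected number of points in
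$[-y,y]$ is asymptotic to $(3\sqrt3/4\pi)\,y^{4/3}$ \cite[Cor.~2.4]{DXZ}. So
every $Y_j^n(\t_n)$ converges in law on $\R$, and by log-concavity its mean
converges. Hence $\E Y_j^n$ converges locally uniformly to a continuous
function $\mu_j$. With Lemma 2 and Kolmogorov's criterion this shows that $Y^n$
is tight.

Let $\cP$ be a limit point. It is determinantal with the extended Pearcey
kernel, and $\mu_j-\mu_{j+1}$ is nondecreasing. We record three estimates.
First, the count just quoted, with Markov's inequality and the Borel--Cantelli
lemma for $y=2^i$, shows that at a fixed time almost surely
\be|\cP_j(\t)|\ge|j|^{2/3}\quad\mbox{for large }|j|.\label{growth}\ee
Second, by Lemma 2 the H\"older norms of $\xi_j=\cP_j-\mu_j$ on a compact set
have moments of all orders bounded uniformly in $j$. So for each $\eta>0$ there
is a random $C$ such that on this set
\be|\xi_j(\t)-\xi_j(\t')|\le C\,(1+|j|)^\eta\,|\t-\t'|^{1/2-\eta}
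\quad\mbox{for all }j.\label{holder}\ee
Third, the equal-time kernel is smooth, so its correlation functions are
locally bounded by a constant times the square of the Vandermonde determinant.
Hence for bounded $\t$ and fixed $y$
\be\begin{split}
\Pr\big(\cP_j-\cP_{j+1}<\ep,\ |\cP_j|\le y\big)&=O(\ep^3),\\
\Pr\big(\cP_j-\cP_{j+2}<\ep,\ |\cP_j|\le y\big)&=O(\ep^8).
\end{split}\label{small}\ee

If $\cP_j-\cP_{j+1}$ vanishes in an interval of length $\dl$, then by
(\ref{holder}) and the monotonicity of its mean it is $O(\dl^{1/2-\eta})$ at the
left end-point. Summing the first bound in (\ref{small}) over $O(\dl^{-1})$
intervals shows that almost surely the paths never meet. The law of avoiding
Brownian bridges depends continuously on strictly ordered boundary data, so
$\cP$ inherits the Brownian Gibbs property of $Y^n$, as in \cite{CH}. In
particular the increments of finitely many paths over a compact interval have
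a law absolutely continuous with respect to Wiener measure.

It remains to show that the limit point is unique. From (\ref{growth}) at an
earlier time, (\ref{holder}) and the monotonicity of the mean gaps, we see that
$\cP_j(\t)\to\mp\iy$ as $j\to\pm\iy$, simultaneously for all $\t$. Couple two
limit points so that their unlabelled configurations agree at rational times.
Then $\cP'_j(\t)=\cP_{j+d(\t)}(\t)$ for rational $\t$. By continuity $d$ is
bounded near any real $\t_0$. Any value $d$ which it takes arbitrarily near
$\t_0$ satisfies $\cP_j'(\t_0)=\cP_{j+d}(\t_0)$ for all $j$, and there can be
only one such value. So $d$ is constant, and (\ref{pin}) shows that it is 0.
Thus $Y^n$ converges, and Theorem 2 follows from Theorem 1.

For the bulk take zero drifts and $T=N$, let $k$ be uniform among the integers
within $\sqrt N$ of $N/2$, and subtract $Y_k(N)$ from all the paths. We use
classical facts about the GUE \cite{Gu,TWD}. Within $O(\sqrt N)$ of the origin
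the extended kernel is uniformly asymptotic, up to conjugation, to the extended
sine kernel of density $1/\pi$. The number of points above $y$ is there
$N/2-y/\pi+o(\sqrt N)$ in probability, and $\E Y_{k+j}(N)=O(\sqrt N)$. So $Y_k(N)$
is asymptotically a uniformly chosen point in $[-\pi\sqrt N,\pi\sqrt N]$. The
unlabelled configurations seen from it converge to the extended sine process
under its Palm measure, and the labels at time 0 are fixed by the chosen point.
Since $\E Y_j(x)$ is proportional to $\sqrt x$, the mean increments tend to 0.
Lemma 2 then gives tightness, and gives (\ref{holder}) for the paths
themselves. The argument of the last paragraph identifies the labels at all
times. Theorem 1, modulo constants, now shows that
\[\la_{k+j}(s,N+t)-\la_k(0,N),\qquad j\in\Z,\]
converges to a field given by (\ref{main}). This is the sine sheet.

\sect{6}{VI. The wave equation}

We turn to Theorem 3. Let $\la$ be any continuous ordered field which has the
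law of $\cP$ along every nested path, and now write $g_k=\la_k-\la_{k+1}$. The
functions $\xi_j(z)=\la_j(z)-\mu_j(t-s)$ have sub-Gaussian increments in both
coordinate directions. So (\ref{holder}) holds for them on compact subsets of
the plane, with $z,z'$ in place of $\t,\t'$.

Cover a compact set by $O(\dl^{-2})$ squares of side $\dl$. If $g_k$, or
$g_k+g_{k+1}$, vanishes in a square then it is $O(\dl^{1/2-\eta})$ at the corner
where $t-s$ is least. Restrict to the event that the constant in
(\ref{holder}) and the relevant $|\la_j|$ are below a fixed bound. By
(\ref{small}) the expected number of squares containing a triple point is
$O(\dl^{2-8\eta})$, and the expected number meeting $\{g_k=0\}$ is
$O(\dl^{-1/2-3\eta})$. So almost surely there are no triple points, and the
collision sets have dimension at most $1/2$. Together with Section II this
shows that the Pearcey sheet is elastic.

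From now on $\la$ is any elastic sheet in equilibrium. We work at time $u=0$,
on the line $\Gamma=\{(-x/2,x/2)\}$. Other times are treated in the same way.
Since $\Gamma$ is a nested path, the positions $P_j(x)=\la_j(-x/2,x/2)$ form a
Pearcey process and so are strictly ordered. By (E1), in a neighborhood of
$\Gamma$ (depending on $j$) the function $\la_j$ is the sum of a function of $s$
and a function of $t$. Thus we have there d'Alembert's formula
\be\la_j(s,t)=\tfrac12\big(P_j(2t)+P_j(-2s)\big)
+\tfrac12\big(V_j(2t)-V_j(-2s)\big),\label{dAl}\ee
with a unique continuous $V_j$ such that $V_j(0)=0$. The velocity $\pl_u\la_j$ on
$\Gamma$ is the distribution $V_j'$.

Let $\Gamma_\dl$ be the staircase through the origin which alternately increases
$t$ by $\dl$ and decreases $s$ by $\dl$. On a compact range and for small $\dl$,
(\ref{dAl}) shows that $V_j(x)$, for $x\in2\dl\Z$, is the alternating sum of the
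increments of $\la_j$ along $\Gamma_\dl$ between 0 and $x$. Along $\Gamma_\dl$ the
field is a Pearcey process, and it converges to $P$. So $(P,V)$ has the limit
law of a Pearcey process paired with the alternating sums of its own increments
over steps of length $\dl$.

For Brownian motion these sums converge, jointly with the motion, to an
independent Brownian motion. (Everything is Gaussian, and the covariances
converge.) The limit of the sums is therefore unchanged when the measure is
weighted by any integrable function of the motion. By the absolute continuity
noted in Section V, it follows that the $V_j$ are independent standard Brownian
motions, independent of $P$. This proves (b).

Now we come to uniqueness. Suppose $\la$ and $\la'$ are two elastic sheets in
equilibrium with the same $P$ and $V$. Fix $b>0$ and the triangle
\[\Delta=\{s+t\ge0,\ s\le b,\ t\le b\}.\]
Let $D_j$ be the closure of the set of $z\in\Delta$ where
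$\la_j(z)\ne\la_j'(z)$. By (\ref{dAl}) it does not meet $\Gamma$. Call $z\in D_j$
{\it first} for $j$ if $D_j$ has no other point $z'\le z$. A nonempty $D_j$ has a
first point below each of its points. If $z\notin\Gamma$ and $D_j$ has no point
$z'\le z$ other than possibly $z$, then $\la_j(z)=\la_j'(z)$ by continuity.

We claim that if $z$ is first for $k$, then there is $k'=k\pm1$ such that the
strings $k$ and $k'$ collide at $z$ in one of the two sheets, and $D_{k'}$ has a
point $z'\le z$ different from $z$. Let $I$ be the set of $j$ with
$\la_j(z)=\la_k(z)$, and define $I'$ similarly from $\la'$. Each has one or two
elements. If the claim fails then no $j\in I\cup I'$ has such a point $z'$, so
$\la_j(z)=\la_j'(z)$ for these $j$, and $I=I'$. Write $z=(s,t)$ and let
\[R=\Delta\cap\big([s-\ep,s+\dl]\times[t-\ep,t+\dl]\big).\]
For $\ep$ small and $\dl\le\ep$ this is a rectangle on which the strings of $I$
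meet no others, in either sheet. For $\dl$ small enough its lower sides miss the
compact sets $D_j$, $j\in I$. Then (E1) or (E2) gives $\la_k=\la_k'$ on $R$, which
contradicts $z\in D_k$. This proves the claim.

Suppose some $D_k$ is nonempty. The claim produces a strictly decreasing
sequence of points $z_0,z_1,\ldots$ and indices $k_0=k,k_1,\ldots$ with $z_i$
first for $k_i$ and $|k_{i+1}-k_i|=1$. No index can recur, since of two distinct
comparable points only one can be first for it. So the indices are monotone. We
treat the case $k_i=k+i$, the other being symmetric.

Let $z_*=(b,-b)$. This is the point of $\Delta$ where $t-s$ is least, and the two
sheets agree there. Subtract constants from the $\xi_j$ and $\xi_j'$ so that they
vanish at $z_*$, and let $e_i$ be the common value of $\xi_{k_i}$ and
$\xi'_{k_i}$ at $z_i$. Let $\hat\xi$ denote $\xi$ or $\xi'$, according to the sheet
in which strings $k_i$ and $k_{i+1}$ collide at $z_i$. The mean gap at $z_i$ is at
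least the mean gap at $z_*$, so the collision implies
\[g_{k_i}(z_*)\le\hat\xi_{k_{i+1}}(z_i)-e_i=
\big(\hat\xi_{k_{i+1}}(z_i)-\hat\xi_{k_{i+1}}(z_{i+1})\big)+e_{i+1}-e_i.\]
We sum over $i<m$. Since the $z_i$ decrease, $\sum|z_i-z_{i+1}|$ is finite. So
(\ref{holder}) and H\"older's inequality give
\[\la_k(z_*)-\la_{k+m}(z_*)\le C\,m^\eta\Big(1+\sum_{i<m}
|z_i-z_{i+1}|^{1/2-\eta}\Big)=O(m^{1/2+2\eta}).\]
For $\eta<1/12$ this contradicts (\ref{growth}). Hence $\la=\la'$ on $\Delta$, and
so for all $u\ge0$.

By (b) any two elastic sheets in equilibrium have the same law of positions and
velocities at a given time. Couple them so that these agree, and so that the
sheets are conditionally independent given them. They then agree at all later
times. Thus they have the same law after the given time, which is arbitrary,
and this proves (a). It also shows that the future is a measurable function of
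the positions and velocities. For the Pearcey sheet so is the past, because the
symmetry $(s,t)\to(-t,-s)$ reverses $u$. This completes the proof of (c).

Finally we prove the lower bound in (d). By (E2), a small square of side $\dl$
which meets the collision set has $\nu_k$-measure equal to the maximum over it
of 0 and $-w_k$. By (\ref{wlow}), which used only the monotonicity of the mean
gaps, and (\ref{holder}), this is $O(\dl^{1/2-\eta})$. So by the mass distribution
principle the dimension is at least $1/2$, provided $\nu_k\ne0$.

Suppose $\nu_k=0$. Then (\ref{wave}) gives $\pl_s\pl_tg_k\le0$, so for $u>0$ the
gap $g_k$ is at most the free solution (\ref{dAl}) with the same data. Put
$G=P_k-P_{k+1}$ and $W=V_k-V_{k+1}$. Evaluating at $(m^6/2,\,0)$ we obtain
\[0\le G(0)+G(-m^6)-W(-m^6)\qquad\mbox{for all }m\ge1.\]
Since $\E\,G(-m^6)\le\E\,G(0)$, the Borel--Cantelli lemma gives $G(-m^6)\le m^2$
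for large $m$. But $W$ is a Brownian motion, so by the zero-one law
$W(-m^6)\ge m^3$ for infinitely many $m$. Hence $\nu_k=0$ has probability zero.
This completes the proof of Theorem 3.

\end{document}
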